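\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\PP}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cI}{\mathcal I}
\newcommand{\ve}{\varepsilon}
\newcommand{\lr}{\leftrightarrow}
\newcommand{\nlr}{\nleftrightarrow}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\dd}{\,\mathrm d}
\DeclareMathOperator{\cp}{cap}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Ann}{Ann}

\title{The critical point of spread-out percolation in low dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
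\maketitle

\begin{abstract}
Consider bond percolation on $\Z^d$, $d=2$ or $3$, with an edge between any two vertices at distance at most $R$. Let $V$ be the size of a neighborhood and $\sigma^2$ the variance of one coordinate of a uniform point in it. We prove that $\sigma^{d-1}(Vp_c-1)$ converges, as $R\to\infty$, to the critical parameter of the measure-valued epidemic of Lalley, Perkins and Zheng. The limit is the same for all norms having the symmetries of the lattice. This settles a conjecture of Frei and Perkins, for which the order of magnitude was known. The proof combines the convergence of the local time of a cluster with a renormalization scheme that works uniformly in $R$ inside the critical window.
\end{abstract}

\section{Introduction}

This paper is concerned with the critical point of Bernoulli percolation with long but bounded edges. Let $\Omega$ be the closed unit ball of a norm on $\R^d$. Two distinct points $x,y\in\Z^d$ are joined by an edge when $x-y\in R\Omega$, and edges are open independently with probability $p$. We write $p_c=p_c(R)$ for the infimum of the values of $p$ at which there is an infinite open cluster, and $V=\#(R\Omega\cap\Z^d)$. When $R$ is large a cluster resembles a branching random walk, and Penrose \cite{Pen} proved that $Vp_c\to1$ for $d\geq2$. The correction $Vp_c-1$ measures how much a cluster obstructs its own growth. When $\Omega$ is a cube, the following is known.
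\begin{itemize}
\item If $d>6$, van der Hofstad and Sakai \cite{HS} showed by the lace expansion that $Vp_c-1$ is asymptotic to an explicit multiple of $R^{-d}$.
\item If $d=4,5,6$, Hong \cite{H2} obtained lower bounds, of order $R^{-4}\log R$ for $d=4$ and $R^{-d}$ otherwise.
\item If $d=2,3$, there are constants $0<c<C<\infty$ such that, for large $R$,
\begin{equation}\label{order}
cR^{1-d}\leq Vp_c-1\leq CR^{1-d}.
\end{equation}
The lower bound is due to Frei and Perkins \cite{FP} and the upper bound to Hong \cite{H1}.
\end{itemize}
Guided by the phase transition that Lalley, Perkins and Zheng \cite{LPZ} had established for a continuum epidemic, Frei and Perkins conjectured that $Vp_c-1$ is asymptotic to a constant multiple of $R^{1-d}$ when $d=2,3$. To our knowledge, \eqref{order} is the best result so far. We prove the conjecture and identify the constant.

Our standing assumptions are as follows.
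\begin{itemize}
\item The dimension $d$ is $2$ or $3$.
\item The set $\Omega$ is invariant under permutations and sign changes of the coordinates. We put $\sigma^2:=V^{-1}\sum_{x\in R\Omega\cap\Z^d}x_1^2$.
\end{itemize}
The continuum epidemic is a super-Brownian motion whose mass grows at rate $\theta$ and is killed at a rate equal to its own local time. It has a critical parameter $\theta_c=\theta_c(d)\in(0,\infty)$, see Section~\ref{sec-cont}. Theorem~\ref{main} below states that
\begin{equation}\label{intro-main}
\lim_{R\to\infty}\sigma^{d-1}\,(Vp_c-1)=\theta_c .
\end{equation}
For $\Omega=[-1,1]^d$ this reads $Vp_c-1\sim3^{(d-1)/2}\theta_c\,R^{1-d}$.

A first ingredient is Theorem~\ref{conv}, which shows that the breadth-first exploration of a cluster converges to the continuum epidemic. Lalley and Zheng \cite{LZ} proved such a result, by means of likelihood ratios, for a model with a large village at each site. We follow instead the idea used by Le Gall and Lin \cite{LL} to count the sites visited by a tree-indexed random walk. A microscopic count of this kind is not a continuous function of the occupation measure. When $d\leq3$, however, a second moment estimate allows one to replace the discrete local time by its macroscopic averages, to which weak convergence applies. Here the quantity to be counted is the number of pairs of neighboring vertices in a cluster. Our second moment estimate comes from the Fourier transform of a discrete Tanaka formula; formulas of this type also appear in \cite{H1}.

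A scaling limit says nothing directly about infinite clusters, and the main difficulty is to show that survival in the continuum implies percolation for large finite $R$. We use the dynamic renormalization of Grimmett and Marstrand \cite{GM}, in which an explored cluster is restarted by opening a few extra edges. We can only afford a relative increase of $p$ of order $R^{1-d}$, and the usual estimate for this step then degenerates. A second principle from \cite{LL} suggests the remedy: in low dimensions, what is hit should carry positive local time. Lemmas~\ref{ext} and~\ref{cross} are quantitative forms of this principle. The first says that a cluster which is likely to reach a sparse random subset of a set $S$ touches $S$ on the scale of local time. The second says that a cluster crossing a wide annulus has large volume and large random walk capacity there. Sets of large capacity then take the place of the fully open boxes of \cite{GM}. For comparisons between critical clusters and branching random walk in high dimensions, with fixed range, see \cite{CCFK,Sch}.

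We rely on \cite{LPZ} for the uniqueness of the continuum epidemic and for the existence of $\theta_c$. The bounds \eqref{order} are not used. The symmetry of $\Omega$ makes the limit isotropic and is needed to steer the renormalization.

Section~\ref{sec-prel} collects notation and basic estimates. Section~\ref{sec-lt} deals with local times and the scaling limit. We prove \eqref{intro-main} in Section~\ref{sec-pc}, and Section~\ref{sec-open} lists some questions.

\section{Preliminaries on random walk, percolation and the continuum epidemic}\label{sec-prel}

All statements are meant for $R$ large enough. The positive constants $c,C$ do not depend on $R$, but may depend on $d$, $\Omega$ and the parameter $\theta$ introduced below.

\subsection{Scaling and random walk}

Set $\ell:=\lfloor\sigma^{(d+1)/2}\rfloor$ and $N:=\ell^{d/3}$. For $d=2,3$ we have
\begin{equation}\label{scales}
N\sim\sigma^{d-1},\qquad N\sigma^2/\ell^2\to1,\qquad V\asymp N^{3-d/2}.
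\end{equation}
In particular $N/V\to0$. From now on we work on $\Lambda:=\ell^{-1}\Z^d$. This lattice contains $\Z^d$, has $N^3$ points per unit volume, and its edges have length $O(N^{-1/2})$. Let $B(x,r):=\{y\in\Lambda:\|y-x\|_\infty\leq r\}$, $B(r):=B(0,r)$ and $\Ann(r):=B(2r)\setminus B(r)$. We identify subsets of $\Lambda$ with their indicator functions, and write $\ip fg:=\sum_xf(x)g(x)$ and, for $f\geq0$, $|f|:=\ip f1$.

Let $P(x,y):=1/V$ if $\ell(x-y)\in R\Omega$, and $P(x,y):=0$ otherwise. By \eqref{scales}, the random walk $(W_n)$ with kernel $P$, sped up by $N$, converges to standard Brownian motion. Put $\chi_\omega(x):=e^{i\omega\cdot x}$ and define $\widehat P$ by $P\chi_\omega=\widehat P(\omega)\chi_\omega$. On $\T:=[-\pi\ell,\pi\ell]^d$,
\begin{equation}\label{fourier}
1-|\widehat P(\omega)|\geq c\min(|\omega|^2/N,1),\qquad \int_\T|\widehat P|^2\leq CN^{d/2}.
\end{equation}
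The first bound holds because the step distribution dominates a fixed multiple of the uniform law on a cube of comparable size, whose transform is a product of Dirichlet kernels. The second is Parseval's identity. By Fourier inversion,
\begin{equation}\label{heat}
s_n:=\sup_{x,y}P^n(x,y)\leq CN^{-3}(N/n)^{d/2},\qquad n\geq1 .
\end{equation}
In the same way we get the local limit theorem: $N^3P^n(x,y)$ differs from the Brownian transition density at time $n/N$ by $o(1)$, uniformly in $x,y$ and for $n/N$ in compact subsets of $(0,\infty)$. Since $d\leq3$, \eqref{heat} gives
\begin{equation}\label{sums}
\sum_{n\geq1}e^{-n/N}s_n=o(1/N),\qquad \sum_{n\geq1}n\,e^{-n/N}s_n\leq C/N .
\end{equation}

\subsection{Capacity}

Kill the walk with probability $1/N$ at each step. Its Green function $G:=\sum_{n\geq0}(1-1/N)^nP^n$ is positive definite, and $G1=N$. For finitely supported $f\geq0$,
\begin{equation}\label{energy}
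\ip f{Gf}\leq\ip ff+CN\ip f{Pf}.
\end{equation}
To check this, tile $\Lambda$ by cubes $Q$ of side $cN^{-1/2}$, so small that $P=1/V$ on $Q\times Q$. Since $P^2\leq1/V$ and $P^2$ links each cube to a bounded number of cubes, we have $\ip f{P^2f}\leq CV^{-1}\sum_Q\ip fQ^2\leq C\ip f{Pf}$. Moreover $\ip f{P^nf}\leq\ip f{P^2f}$ for $n\geq2$.

For a finite set $S$ and $x\in S$, let $e_S(x)$ be the probability that the killed walk from $x$ never returns to $S$, and set $e_S=0$ off $S$. By the last exit decomposition, $Ge_S(y)$ is the probability that the killed walk from $y$ visits $S$. Define
\[
\cp(S):=N^{-2}|e_S|=N^{-3}|Ge_S| .
\]
This set function is increasing and subadditive, and $N^{-3}|S|\leq\cp(S)\leq N^{-2}|S|$. If $f\geq0$ is supported on $S$, then $|f|=\ip f{Ge_S}$, and the Cauchy--Schwarz inequality yields
\begin{equation}\label{variational}
|f|^2\leq N^2\cp(S)\,\ip f{Gf}.
\end{equation}

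We use three kinds of auxiliary random sets, always independent of each other and of the percolation.
\begin{itemize}
\item For $\mu:\Lambda\to\R_+$, $\Pi(\mu)$ is the support of a Poisson process with intensity $\mu$. We call $\mu$ \emph{admissible} if $G\mu\leq1/N$. For instance $e_S/N$ is admissible, with total mass $N\cp(S)$.
\item $\Gamma$ and $\Gamma'$ are copies of $\Pi(\mu)$ for the admissible intensity $\mu\equiv N^{-2}$.
\item For $s\in(0,1]$, $\cI_s$ is the union of the ranges of independent killed walks, a Poisson number with mean $sN^{-3}$ being started at each vertex. This is a finitary random interlacement in the sense of Bowen \cite{Bo}, and
\begin{equation}\label{soup}
\PP(\cI_s\cap S=\varnothing)=e^{-s\cp(S)} .
\end{equation}
\end{itemize}
A random set $A$ is \emph{sparse} if $\PP(A\cap S=\varnothing)\geq\exp(-|S|/N^2)$ for every finite $S$. Subsets of $\Gamma$ and of $\cI_s$ are sparse.

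\subsection{Percolation}

Under $\PP_\theta$, edges are open with probability $p=p(\theta):=\beta/V$, where $\beta:=1+\theta/N$. We write ``$A\lr A'$ in $U$'' if some open path, possibly of length zero, joins $A$ to $A'$ and has all its vertices in $U$. The cluster of $A$ in $U$ is $\{x:A\lr x\text{ in }U\}$. We refer to \cite{Gr} for the Harris and BK inequalities. We also need the mean-field bound of Aizenman and Barsky, in a form that follows from \cite[Theorem 1.1]{DT}:
\begin{equation}\label{meanfield}
\PP_\theta(0\lr\infty)\geq1-p_c/p(\theta).
\end{equation}
Two elementary facts will be used repeatedly. For $u\geq0$ we have $1-e^{-u}\leq u/(1+u/2)$. If $0\leq w\leq1$, then
\begin{equation}\label{product}
\prod_{y:P(x,y)>0}(1-pw(y))\geq\exp(-\beta_*Pw(x)),\qquad\text{where }\beta_*:=\frac\beta{1-p}\leq1+\frac{\theta+1}N .
\end{equation}

\begin{lemma}\label{apriori}
For every $\theta>0$ there is a constant $\lambda\geq2(\theta+1)$ such that, for every $x\in\Lambda$:
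\begin{itemize}
\item[\rm(i)] the $\PP_\theta$-probability that an open self-avoiding path of length $\lceil N\rceil$ starts at $x$ is at most $\lambda/N$;
\item[\rm(ii)] $\PP_\theta(x\lr A)\leq\lambda/N$ if $A=\Pi(\mu)$ with $\mu$ admissible, or if $A$ is sparse and independent of the percolation.
\end{itemize}
\end{lemma}

\begin{proof}
(i) Let $w_n$ be the corresponding probability for length $n$. Decomposing according to the first edge and using the Harris inequality and \eqref{product}, we get $w_{n+1}\leq1-e^{-\beta_*w_n}$. Hence $1/w_{n+1}\geq1/(\beta_*w_n)+1/2$, and $1/w_{\lceil N\rceil}\geq cN$.

(ii) Let $w(x):=\PP_\theta(x\lr\Pi(\mu))$. The same argument gives $w\leq\mu+1-\exp(-\beta_*Pw)$. For $u\in[0,1]$,
\[
1-e^{-\beta_*u}\leq\beta_*u-u^2/3\leq(1-1/N)u+CN^{-2}.
\]
Iterating, we obtain $w\leq G(\mu+CN^{-2})\leq(1+C)/N$. For sparse $A$, conditioning on the cluster of $x$ shows that $\PP_\theta(x\lr A)\leq\PP_\theta(x\lr\Gamma)$.
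\end{proof}

\subsection{The continuum epidemic}\label{sec-cont}

Let $X_0$ be Lebesgue measure on $[0,1]^d$, and let $\theta>0$. The continuum epidemic is a continuous process $X$, with values in the finite measures on $\R^d$, having the following properties. The occupation measure $\int_0^tX_s\dd s$ has a jointly continuous density $L_t(x)$, called the local time. For $\varphi\in C_c^\infty(\R^d)$,
\begin{equation}\label{MP}
X_t(\varphi)=X_0(\varphi)+\int_0^tX_s\bigl(\tfrac12\Delta\varphi+\theta\varphi-L_s\varphi\bigr)\dd s+M_t(\varphi),
\end{equation}
where $M(\varphi)$ is a continuous martingale with quadratic variation $\int_0^tX_s(\varphi^2)\dd s$. Lalley, Perkins and Zheng \cite{LPZ} proved that this process exists and is unique in law. They also proved that there is $\theta_c\in(0,\infty)$ such that $X$ dies out in finite time a.s.\ if $\theta<\theta_c$, and survives forever with positive probability if $\theta>\theta_c$.

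Without the term $L_s\varphi$, \eqref{MP} characterizes super-Brownian motion with growth rate $\theta$ (see \cite{Per}). That process has bounded support on bounded time intervals, and it has a jointly continuous local time. The latter fact is Sugitani's theorem \cite{Su} when the growth rate is zero, and it extends to other rates by Dawson's Girsanov formula.

\section{Asymptotics for the local time of a cluster}\label{sec-lt}

In this section $\theta>0$ is fixed and we argue under $\PP_\theta$. Let $\xi_0:=\Gamma\cap[0,1)^d$, let $\xi_n$ be the set of vertices at distance $n$ from $\xi_0$ in the open subgraph, and let $\rho_n:=\xi_0+\dots+\xi_{n-1}$. Set
\[
X^R_t:=\frac1N\sum_{x\in\xi_{\lfloor Nt\rfloor}}\delta_x,\qquad
Y^R_t:=\frac1{N^2}\sum_{x\in\rho_{\lfloor Nt\rfloor}}\delta_x=\int_0^{\lfloor Nt\rfloor/N}X^R_s\dd s .
\]
Given $\mathcal F_n:=\sigma(\xi_0,\dots,\xi_n)$, the variables $\xi_{n+1}(y)$, $y\in\Lambda$, are independent Bernoulli variables with means
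\[
q_n(y)=(1-\rho_{n+1}(y))\bigl(1-(1-p)^{VP\xi_n(y)}\bigr).
\]
The loss $\kappa_n:=\beta P\xi_n-q_n$ satisfies
\begin{equation}\label{loss}
0\leq\kappa_n-\beta\rho_{n+1}P\xi_n\leq\tfrac12(\beta P\xi_n)^2 .
\end{equation}
For bounded $f$, let $K_n(f):=\sum_{j<n}\ip{\kappa_j}f$ and $M_n(f):=\sum_{j<n}\ip{\xi_{j+1}-q_j}f$. Then
\begin{equation}\label{tanaka}
\ip{\xi_n}f=\ip{\xi_0}f+\ip{\rho_n}{\beta Pf-f}-K_n(f)+M_n(f),
\end{equation}
and $M_n(f)$ is a martingale with bracket $\sum_{j<n}\sum_yq_j(y)(1-q_j(y))|f(y)|^2$. We also note that Lemma~\ref{apriori}(i), applied to the edges not yet examined, gives
\begin{equation}\label{die}
\PP_\theta(\xi_{n+\lceil N\rceil}\neq\varnothing\mid\mathcal F_n)\leq\lambda|\xi_n|/N .
\end{equation}

Let $\bar\xi$ be the branching random walk with $\bar\xi_0=\xi_0$ in which, given the past, the $\bar\xi_{n+1}(y)$ are independent and binomial with parameters $VP\bar\xi_n(y)$ and $p$. By induction, the two processes can be coupled so that $\xi_n\leq\bar\xi_n$ for all $n$. Below, a \emph{test function} is the sum of a constant and a function in $C_c^\infty(\R^d)$.

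\begin{lemma}\label{moments}
Fix $t>0$ and a test function $\varphi$, and let $n=\lfloor Nt\rfloor$. With constants that may depend on $t$ and $\varphi$,
\begin{align}
&\E\sum_{j<n}\ip{\xi_j}{(P+P^2)\xi_j}=o(N),\label{samegen}\\
&\E\sum_x\rho_n(x)\rho_n(x+z)\leq CN\qquad\text{for }z\in\Lambda\setminus\{0\},\label{twopoint}\\
&\E\,|Y^R_t(\varphi\chi_\omega)|^2\leq C\bigl((1+|\omega|)^{-4}+N^{-2}\bigr)\qquad\text{for }\omega\in\T.\label{spectrum}
\end{align}
\end{lemma}

\begin{proof}
The usual recursions for a branching process give $\E|\bar\xi_j|^2\leq CN^2$ for $j\leq n$, and so $\E|\rho_n|^2\leq CN^4$. Let $a_{ij}(z):=\E\sum_x\bar\xi_i(x)\bar\xi_j(x+z)$. For $i\leq j\leq n$,
\[
a_{00}\leq N^{-1}+N\mathbf 1_{\{0\}},\qquad a_{i+1,i+1}\leq\beta^2P^2a_{ii}+CN\mathbf 1_{\{0\}},\qquad a_{ij}=(\beta P)^{j-i}a_{ii}.
\]
Therefore
\[
a_{ij}(z)\leq CN^{-1}+CN\sum_{l=0}^iP^{j-i+2l}(0,z).
\]
The left side of \eqref{samegen} is thus at most $C+CN^2\sum_{l=1}^{2n}s_l$. When $z\neq0$ the terms involving $P^0$ vanish, and the left side of \eqref{twopoint} is at most $CN+CN^2\sum_{l=1}^{2n}ls_l$. Both claims now follow from \eqref{sums}.

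If $\|f\|_\infty\leq1$, then $\E|M_n(f)|^2\leq\beta\,\E|\rho_n|\leq CN^2$. Taking $f=1$ in \eqref{tanaka}, we deduce that $\E K_n(1)^2\leq CN^2$. Taking $f=\chi_\omega$, we get
\[
(1-\widehat P(\omega))\,|\ip{\rho_n}{\chi_\omega}|\leq|\xi_0|+|\xi_n|+\frac\theta N|\rho_n|+K_n(1)+|M_n(\chi_\omega)| .
\]
Each term on the right has $L^2$ norm at most $CN$. Together with \eqref{fourier} and $\E|\rho_n|^2\leq CN^4$, this proves \eqref{spectrum} for constant $\varphi$. The map $\omega\mapsto Y^R_t(\chi_\omega)$ is $2\pi\ell\Z^d$-periodic, so for $\omega\in\T$ and $\omega'\in\R^d$,
\[
\|Y^R_t(\chi_{\omega+\omega'})\|_2\leq C(1+|\omega'|)^2\bigl((1+|\omega|)^{-2}+N^{-1}\bigr).
\]
Integrating against the Fourier transform of $\varphi\in C_c^\infty$ completes the proof.
\end{proof}

We can now replace the accumulated loss by a continuous function of the occupation measure. For a finite measure $\nu$ and $h>0$, set
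\[
\Phi_h^\varphi(\nu):=(2\pi)^{-d}\int_{|\omega|\leq h}\nu(\varphi\chi_\omega)\,\nu(\chi_{-\omega})\dd\omega .
\]
This is continuous for weak convergence. If $\nu$ has a square integrable density $L$, then $\Phi^\varphi_h(\nu)\to\int\varphi L^2$ as $h\to\infty$.

\begin{proposition}\label{localtime}
For every $t>0$ and every test function $\varphi$,
\[
\lim_{h\to\infty}\limsup_{R\to\infty}\E\Bigl|\frac2NK_{\lfloor Nt\rfloor}(\varphi)-\Phi^\varphi_h(Y^R_t)\Bigr|=0 .
\]
\end{proposition}

\begin{proof}
Let $n=\lfloor Nt\rfloor$. By \eqref{twopoint}, $\E\ip{\rho_n}{P\rho_n}\leq CN+CN^2/V\leq CN$. By \eqref{loss} and \eqref{samegen}, up to an error that is $o(N)$ in $L^1$, $K_n(\varphi)$ equals
\[
\sum_{i\leq j<n}\ \sum_{x\in\xi_j,\,y\in\xi_i}P(x,y)\varphi(y).
\]
The terms with $i=j$ contribute $o(N)$. Replacing $\varphi(y)$ by $\varphi(x)$ also costs $o(N)$, since edges are short. By symmetry, $2K_n(\varphi)-\ip{\varphi\rho_n}{P\rho_n}$ is $o(N)$ in $L^1$.

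Fix $\delta\in(0,1)$, and let $P_\delta$ be the composition of $P$ with the uniform average over $B(\delta R/\ell)$. Since $\Omega$ is convex, $\sum_z|P-P_\delta|(0,z)\leq C\delta$, and clearly $|P-P_\delta|(0,0)\leq1/V$. By \eqref{twopoint},
\[
N^{-1}\,\E|\ip{\varphi\rho_n}{(P-P_\delta)\rho_n}|\leq C\delta+o(1).
\]
Next, Fourier inversion gives
\[
N^{-1}\ip{\varphi\rho_n}{P_\delta\rho_n}=(2\pi)^{-d}\int_\T\widehat P_\delta(\omega)\,Y^R_t(\varphi\chi_\omega)\,Y^R_t(\chi_{-\omega})\dd\omega .
\]
On $\{|\omega|\leq h\}$, $\widehat P_\delta\to1$ uniformly. Also $|\widehat P_\delta|\leq1$, and $\int_\T|\widehat P_\delta|\leq C_\delta N^{d/2}$ by the Cauchy--Schwarz inequality and Parseval's identity. By \eqref{spectrum}, the integral over $\{|\omega|>h\}$ has $L^1$ norm at most $Ch^{d-4}+C_\delta N^{d/2-2}$. We let $R\to\infty$, then $\delta\to0$ and $h\to\infty$.
\end{proof}

\begin{theorem}\label{conv}
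As $R\to\infty$, $X^R$ converges in distribution, in the Skorokhod space of measure-valued paths, to the continuum epidemic with parameter $\theta$.
\end{theorem}

\begin{proof}
Define $\bar X^R$ from $\bar\xi$ as $X^R$ was defined from $\xi$. We have $X^R_0\to X_0$, and it is classical that $\bar X^R$ converges to a super-Brownian motion $\bar X$ with growth rate $\theta$ (this is the martingale argument below with $K=0$; see \cite[Chapter II]{Per}). Let $\bar L$ be its local time. Since $X^R\leq\bar X^R$, the processes $X^R$ satisfy the compact containment condition, and the processes $Y^R$ are $C$-tight, that is, tight with continuous limit points.

Take a subsequence along which $(Y^R,\bar X^R)$ converges to $(Y,\bar X)$. The increments of $Y$ are dominated by those of $\int_0^t\bar X_s\dd s$. Let $L_t(x)$ be the upper limit, as $j\to\infty$, of the mean density of $Y_t$ in the ball of radius $1/j$ about $x$. Then $L_t$ is a density of $Y_t$, and $0\leq L_t-L_s\leq\bar L_t-\bar L_s$ everywhere for $s<t$. So $L$ is continuous in $t$, and it is bounded with bounded support on bounded time intervals.

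By Proposition~\ref{localtime}, the finite-dimensional marginals of $N^{-1}K_{\lfloor Nt\rfloor}(\varphi)$ converge to those of $\frac12\int\varphi L_t^2$, jointly with $Y^R$. For $\varphi=1$ these processes are nondecreasing and the limit is continuous, so they are $C$-tight. The same then holds for any test function, because the increments of $K(\varphi)$ are bounded by $\|\varphi\|_\infty$ times those of $K(1)$.

Consider next the martingale $N^{-1}M_{\lfloor Nt\rfloor}(\varphi)$. We have $0\leq\beta P\xi_j-q_j(1-q_j)\leq\kappa_j+(\beta P\xi_j)^2$. Hence its bracket differs from $Y^R_t(\varphi^2)$ by $o(1)$ in $L^1$, locally uniformly in $t$. Each of its $O(N)$ jumps has fourth moment at most $CN^{-4}\E(|\xi_j|+|\xi_j|^2)\leq CN^{-2}$. These martingales are therefore $C$-tight, and bounded in $L^4$ by Burkholder's inequality.

Finally, $N(\beta P\varphi-\varphi)\to\frac12\Delta\varphi+\theta\varphi$ uniformly. By \eqref{tanaka}, the processes $X^R(\varphi)$ are $C$-tight, and by Jakubowski's criterion \cite[Section II.4]{Per} so are the $X^R$. Any limit point $X$ satisfies $Y_t=\int_0^tX_s\dd s$, and satisfies \eqref{MP} with killing term $\frac12\int\varphi L_t^2$. The measures $X_s(\mathrm dx)\dd s$ and $\mathrm d_sL_s(x)\dd x$ coincide, so that
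\[
\tfrac12\int\varphi L_t^2=\int_0^tX_s(L_s\varphi)\dd s .
\]

It remains to see that $L$ is jointly continuous. Let $T_j$ be the minimum of $j$ and the first time at which $\int_0^tX_s((\theta-L_s)^2)\dd s$ reaches $j$. Then $T_j\uparrow\infty$. The martingales $M(\varphi)$ extend to a martingale measure, and $L$ is predictable. By Girsanov's theorem \cite[Section IV.1]{Per}, there is an equivalent probability under which $X$ evolves up to time $T_j$ as a super-Brownian motion with zero growth rate. Sugitani's theorem shows that $L$ is jointly continuous up to $T_j$. Thus $X$ is a continuum epidemic, and uniqueness in law concludes the proof.
\end{proof}

\section{Asymptotics for the critical point}\label{sec-pc}

We start with three lemmas that do not involve the scaling limit. The first one connects Poisson sets lying at bounded distance from each other.

\begin{lemma}\label{glue}
For every integer $m\geq1$ there is $c_m>0$ with the following property. If $\mu,\mu'$ are admissible and supported in $B(2m)$, and $|\mu'|\geq N$, then, for every $\theta\geq-1$,
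\[
\PP_\theta\bigl(\Pi(\mu)\lr\Pi(\mu')\text{ in }B(3m)\bigr)\geq c_m|\mu|/N .
\]
\end{lemma}

\begin{proof}
By monotonicity we may take $\theta=-1$, and then $\PP_{-1}(x\lr y)\leq G(x,y)$ by counting paths. We first show that, for $x,y\in B(2m)$,
\begin{equation}\label{tau}
\PP_{-1}(x\lr y\text{ in }B(3m))\geq c_mN^{-2}.
\end{equation}
Assume that $x\neq y$, start the walk $W$ at $x$, and let $N\leq n\leq2N$. Then
\begin{equation}\label{confined}
\PP(W_n=y,\ W_i\in B(3m)\text{ for all }i\leq n)\geq c_mN^{-3}.
\end{equation}
Indeed, for small $\delta>0$, the walk goes from any point of $B(y,\sqrt\delta)$ to $y$ in $\lfloor\delta N\rfloor$ steps with probability at least $c\delta^{-d/2}N^{-3}$. The paths that leave $B(y,1)$ contribute at most $C\delta^{1-d/2}N^{-3}$, as one sees by cutting them at the midpoint and using time reversal, Doob's inequality and \eqref{heat}. Fix $\delta$ so that this is less than half of the total. By Donsker's theorem, the first $n-\lfloor\delta N\rfloor$ steps lead to $B(y,\sqrt\delta)$ inside $B(3m)$ with probability bounded below. This proves \eqref{confined}.

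Let $F\geq0$ be a symmetric translation invariant kernel. For $0\leq i<j\leq n$, one of $i$, $j-i$, $n-j$ is at least $n/3$. Bounding the corresponding transition probability by \eqref{heat}, we get
\[
\E[F(W_i,W_j);W_n=y]\leq CN^{-3}\bigl((P^{j-i}F)(0,0)+(P^{n-j+i}F)(x,y)\bigr),
\]
and hence
\[
\E\Bigl[\sum_{i<j}F(W_i,W_j);W_n=y\Bigr]\leq CN^{-3}\Bigl(F(x,y)+N\sum_{1\leq l\leq2N}\sup P^lF\Bigr).
\]
By \eqref{sums}, this is $o(N^{-3})$ when $F$ is the identity, and $O(N^{-3})$ when $F=G$. So \eqref{confined} remains true, with a smaller constant, if we also require that the path be self-avoiding and that $\sum_{i<j}G(W_i,W_j)\leq C_m$.

For a path $\gamma$ with these properties, consider the event that $\gamma$ is open and that no two of its vertices are joined by an open path edge-disjoint from $\gamma$. These events are disjoint, since each makes $\gamma$ the only open self-avoiding path from $x$ to $y$. By \eqref{sums}, $G\leq1/2$ off the diagonal. The Harris inequality then shows that the event has probability at least
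\[
p^n\prod_{i<j}(1-G(\gamma_i,\gamma_j))\geq cV^{-n}e^{-2C_m}.
\]
Summing over $\gamma$ and $n$ gives \eqref{tau}.

Now let $\alpha:=|\mu|/N$. From $G\mu\leq1/N$ and \eqref{tau} we get $\alpha\leq C_m$. Let $Z$ count, with multiplicity, the pairs made of a point of each Poisson process that are connected in $B(3m)$. By \eqref{tau}, $\E Z\geq c_m\alpha$. We bound $\E Z^2$ by the BK inequality and the tree graph inequalities of Aizenman and Newman \cite{AN}, using only that $G\mu,G\mu'\leq1/N$, $G1=N$ and $|G\mu|=N^2\alpha$.
\begin{itemize}
\item Two identical pairs contribute at most $\ip\mu{G\mu'}\leq\alpha$.
\item Pairs sharing one point contribute at most $\ip{G\mu}{(G\mu')^2}+\ip{(G\mu)^2}{G\mu'}\leq2\alpha$.
\item Disjoint pairs in different clusters contribute at most $\alpha^2$.
\item Disjoint pairs in the same cluster give three diagrams, each at most $|G\mu|\,N^{-1}\cdot N\cdot N^{-2}=\alpha$.
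\end{itemize}
Thus $\E Z^2\leq C_m\alpha$, and $\PP(Z>0)\geq(\E Z)^2/\E Z^2\geq c_m\alpha$.
\end{proof}

An \emph{$\ve$-sprinkling} is an independent set of edges, containing each edge with probability $\ve/(NV)$. Its union with a $\PP_\theta$-configuration is dominated by $\PP_{\theta+\ve}$. For finite sets $S$ and $U$, the \emph{extension} $\Ext_{\theta,\ve}(S;U)$ consists of $S$ and of the vertices that can be reached from $S\cap U$ by one sprinkled edge followed by a $\PP_\theta$-open path in $U\setminus S$. Apart from the sprinkling, it depends only on edges with both ends outside $S$.

The next lemma is our substitute for the sprinkling lemma of \cite{GM}. What matters is that the exponent does not depend on $R$.

\begin{lemma}\label{ext}
For all $\theta,\ve>0$ there is $a=a(\theta,\ve)\in(0,1]$ such that the following holds. Let $S,U$ be finite, let $\mu$ be admissible and supported in $S\cap U$, and let $T$ be an independent random subset of $U$. Then
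\[
\PP\bigl(\Ext_{\theta,\ve}(S;U)\cap T=\varnothing\bigr)\leq\PP_\theta\bigl(\Pi(\mu)\nlr T\text{ in }U\bigr)^a .
\]
\end{lemma}

\begin{proof}
Set $J:=\infty$ if $T$ meets $S$. Otherwise, let $\cD$ be the cluster of $T$ in $U\setminus S$, and let $J$ be the number of edges, open or not, between $\cD$ and $S\cap U$. The left side equals $\E(1-\ve/(NV))^J$.

Suppose that $J<\infty$, and condition on $T$ and $\cD$. This reveals only edges of $U\setminus S$ with an end in $\cD$. An open path in $U$ from $T$ to $\Pi(\mu)$ leaves $\cD$ for the last time through one of the $J$ edges, say $\{v,u\}$ with $u\in S$, and then $u\lr\Pi(\mu)$ in $U\setminus\cD$. For a given edge this is an increasing event of the unrevealed variables. Its probability is at most $p\lambda/N$ by Lemma~\ref{apriori}(ii). The Harris inequality gives
\[
\PP_\theta(\Pi(\mu)\nlr T\text{ in }U)\geq\E(1-p\lambda/N)^J .
\]
With $a:=\min(1,\ve/(4\lambda))$ we have $(1-p\lambda/N)^a\geq1-2ap\lambda/N\geq1-\ve/(NV)$. The result follows from Jensen's inequality.
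\end{proof}

\begin{lemma}\label{cross}
Let $\theta,k,\eta>0$. The following holds for every sufficiently large integer $r$. Let $O$ be one of the sets $B(r)$ and $\Lambda\setminus B(2r)$, and let $O'$ be the other. Let $U\subset\Lambda$ be such that $U\setminus O$ is finite, and let $A\subset O'\cap U$ be sparse and independent of the percolation and of $\Gamma$. If $\cC$ denotes the cluster of $A$ in $U\setminus O$, then
\[
\PP_\theta\bigl(A\lr\Gamma\cap O\text{ in }U,\ \cp(\cC\cap\Ann(r))\leq k\bigr)\leq\eta .
\]
\end{lemma}

\begin{proof}
Write $\mathcal E$ for the event $\{A\lr\Gamma\cap O\text{ in }U\}$. We explore $\cC$ one vertex at a time. Initially the vertices of $A$ are discovered. At each step we process a discovered, unprocessed vertex $x\in U\setminus O$: we examine its edges to the undiscovered vertices of $U$, and discover the ends of the open ones. We stop when no such $x$ is left, and the processed vertices then form $\cC$. Let $\Xi_j$ be the set of discovered, unprocessed vertices after $j$ steps. Its final value $\Xi_{\rm end}$ is contained in $O$.

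\smallskip
\emph{Step 1: the volume is large.} Consider a shell $\Sigma=B(i+3)\setminus B(i)$ inside $\Ann(r)$. Choose $\psi:\R^d\to[0,1]$, with first and second derivatives bounded by an absolute constant, which is constant on each side of $\{i+1\leq\|x\|_\infty\leq i+2\}$. Its value is $1$ on the side of $O$ and $0$ on the side of $O'$. Let $Z_j:=\exp(-\lambda\ip\psi{\Xi_j}/N)$, so that $Z_0=1$. By \eqref{product}, processing $x$ multiplies $Z$ by a factor whose conditional mean is at least
\[
\exp\bigl(\lambda\psi(x)/N-\beta_*P(1-e^{-\lambda\psi/N})(x)\bigr).
\]
If $x\notin\Sigma$, then $\psi$ is constant on the neighborhood of $x$, and the exponent is nonnegative because $\lambda\geq2(\theta+1)$. If $x\in\Sigma$, the exponent is at least $(\lambda/N)(\psi-\beta_*P\psi)(x)\geq-CN^{-2}$. Hence $Z_j\exp(Cv_j/N^2)$ is a submartingale, where $v_j$ counts the processed vertices of $\Sigma$. Stopping it when $v_j$ exceeds $\delta N^2$, for a fixed $\delta>0$, we obtain
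\[
\E\bigl[1-Z_{\rm end};\ |\cC\cap\Sigma|\leq\delta N^2\bigr]\leq C\delta .
\]
On $\mathcal E$, some vertex of $\Xi_{\rm end}$ is connected to $\Gamma$ outside $\cC$. Given the exploration, this has probability at most $\min(1,\lambda|\Xi_{\rm end}|/N)\leq2(1-Z_{\rm end})$, by Lemma~\ref{apriori}(ii). Therefore
\[
\PP_\theta(\mathcal E,\ |\cC\cap\Sigma|\leq\delta N^2)\leq C\delta .
\]
The region $\mathcal M:=\{x\in\R^d:4r/3<\|x\|_\infty\leq5r/3\}$ contains at least $r/10$ disjoint shells. By Markov's inequality we can fix $\delta$, independently of $r$, so that
\begin{equation}\label{volume}
\PP_\theta\bigl(\mathcal E,\ |\cC\cap\mathcal M|<\delta rN^2/20\bigr)\leq\eta/3 .
\end{equation}

\emph{Step 2: the energy is comparable to the volume.} Let $\phi$ be the convolution of $\mathbf 1_{\mathcal M}$ with the probability density proportional to $\exp(-\sqrt{1+|x|^2})$. Then $0<\phi\leq1$, $\phi\geq c$ on $\mathcal M$, and the first two derivatives of $\phi$ are bounded by $C\phi$, uniformly in $r$. In particular $\beta P\phi-\phi\leq C\phi/N$. Put $f:=\phi\,\mathbf 1_{\cC\cap\Ann(r)}$.

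When $x$ is processed, the sum of $\phi$ over the newly discovered vertices has conditional mean at most $\beta P\phi(x)-\sum_yP(x,y)\phi(y)$, where $y$ ranges over the vertices processed no later than $x$. Summed over $x\in\cC$, the subtracted terms give at least $\frac12\ip f{Pf}$. On the other hand, the sum of $\phi$ over all newly discovered vertices is at least $\ip\phi\cC-\ip\phi A$. If $M$ denotes this sum minus the sum of the conditional means, we get
\[
\tfrac12\ip f{Pf}\leq\ip\phi A+CN^{-1}\ip\phi\cC+M .
\]
The increment $\Delta M$ at the step where $x$ is processed satisfies
\[
\E[e^{\Delta M/N}\mid\text{past}]\leq\exp(\beta P\phi(x)/N^2)\leq\exp(C\phi(x)/N^2).
\]
By the resulting supermartingale, $M\leq CN^{-1}\ip\phi\cC+N\log(3/\eta)$ with probability at least $1-\eta/3$. Since $A$ is sparse and avoids $\Ann(r)$, Lemma~\ref{apriori}(ii) also gives
\[
\E\bigl[N\ip\phi A+\ip\phi{\cC\setminus\Ann(r)}\bigr]\leq\frac CN\sum_{x\notin\Ann(r)}\phi(x)\leq CN^2r^de^{-r/4}.
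\]
For large $r$, the quantity in brackets is thus at most $N^2$ with probability at least $1-\eta/3$.

Let $v:=|f|/N^2$. On the last two events, \eqref{energy} yields $\ip f{Gf}\leq C_\eta N^2(v+1)$, and then \eqref{variational} yields
\[
\cp(\cC\cap\Ann(r))\geq\frac{v^2}{C_\eta(v+1)} .
\]
On $\mathcal E$, outside the event in \eqref{volume}, we have $v\geq c\delta r$. The right side then exceeds $k$ when $r$ is large.
\end{proof}

We now turn survival of the continuum epidemic into a statement about finite boxes. By a \emph{face} we mean one of the $d2^d$ images of $[3,6]\times[0,6]^{d-1}$ under permutations and sign changes of the coordinates. The sets $bH$, where $H$ runs over the faces, cover $\Ann(3b)$.

\begin{lemma}\label{finitesize}
Let $\theta>\theta_c$. Every sequence of values of $R$ tending to infinity has a subsequence along which the following holds. For every $\eta>0$ there is an integer $m_0$ such that, for every $s\in(0,1]$, every sufficiently large integer $b$ and every face $H$,
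\[
\liminf_R\PP_\theta\bigl(\Gamma\cap B(m_0)\lr\cI_s\cap bH\text{ in }B(6b)\bigr)>1-\eta .
\]
\end{lemma}

\begin{proof}
Let $2c_0>0$ be the survival probability of $X$. By Theorem~\ref{conv}, $\liminf_R\PP_\theta(\xi_{\lfloor Nt\rfloor}\neq\varnothing)\geq2c_0$ for every $t$. Put $\delta:=c_0/\lambda$, and apply \eqref{die} at the first $n$ with $|\xi_n|\leq\delta N$. The probability that this time is at most $(t-2)N$ while $\xi_{\lfloor Nt\rfloor}\neq\varnothing$ is at most $c_0$. So the cluster of $\xi_0$ has at least $\delta(t-2)N^2$ vertices with probability at least $c_0-o(1)$. By Lemma~\ref{apriori}(ii), its mean number of vertices in $B(r)$ is at most $Cr^dN^2$. Letting $t\to\infty$, we see that the events
\[
F_r:=\{\Gamma\cap B(1)\lr\Gamma'\setminus B(r)\}
\]
satisfy $\liminf_R\PP_\theta(F_r)\geq c_0$ for every integer $r\geq1$. Choose the subsequence so that $\PP_\theta(F_r)$ has a limit $q(r)$ for every $r$. Then $q(r)$ decreases to some $q_\infty\geq c_0$.

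Let $F'_r\subset F_r$ be the event that the connection occurs in $B(2r)$. It depends only on the configuration in $B(2r)$. A set of capacity $k$ misses $\Gamma'$ with probability at most $e^{-k}$. Hence Lemma~\ref{cross}, with $U=\Lambda$ and with $\Gamma'$ as the target, shows that $\limsup_R\PP_\theta(F_{2r}\setminus F'_r)\to0$ as $r\to\infty$. In particular $\liminf_R\PP_\theta(F'_r)\geq c_0/2$ for large $r$.

Given $\eta_1>0$, choose $j$ with $(1-c_0/2)^j\leq\eta_1$, and then a large $r$ with $j(q(r)-q_\infty)\leq\eta_1$. Consider the translates of $F'_r$ by $(5ri,0,\dots,0)$ for $1\leq i\leq j$. They are independent, so one of them occurs with probability at least $1-\eta_1-o(1)$. For any $n\geq r$, the probability that one of them occurs without the corresponding translate of $F_n$ is at most $\eta_1+o(1)$. With $m_0:=5rj+1$, we conclude that, for every $n$,
\[
\liminf_R\PP_\theta\bigl(\Gamma\cap B(m_0)\lr\Gamma'\setminus B(n)\bigr)\geq1-2\eta_1 .
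\]

Fix $k>0$, and let $\cC$ be the cluster of $\Gamma\cap B(m_0)$ in $B(6b)$. For large $b$, Lemma~\ref{cross} shows that $\cp(\cC\cap\Ann(3b))>d2^dk$ with probability at least $1-3\eta_1-o(1)$. In that case $\cp(\cC\cap bH)>k$ for some face $H$. These $d2^d$ events are increasing and have the same probability. By the Harris inequality, each of them fails with probability at most $(3\eta_1)^{1/(d2^d)}+o(1)$. By \eqref{soup}, the connection in the statement fails with probability at most
\[
(3\eta_1)^{1/(d2^d)}+e^{-sk}+o(1).
\]
We choose $\eta_1$ in terms of $\eta$, which fixes $m_0$, and then $k$ in terms of $s$ and $\eta$.
\end{proof}

Given integers $k$ and $b$, say that a set $S$ is \emph{heavy at} $x\in\Z^d$ if $\cp(S\cap B(bx,b))\geq k$. The next result shows that heaviness propagates, whatever the shape of $S$.

\begin{proposition}\label{step}
Let $\theta>\theta_c$ and $\ve>0$, and consider a subsequence as in Lemma~\ref{finitesize}. There are integers $k\geq1$ and $b\geq k$ such that the following holds for all large $R$ in the subsequence. If a finite set $S$ is heavy at $x$ and $H$ is a face, then, with probability at least $3/4$, the set
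\[
S':=\Ext_{\theta+\ve,\,\ve/400}\bigl(S;B(bx,7b)\bigr)
\]
is heavy at some point of $\Z^d\cap(x+H)$.
\end{proposition}

\begin{proof}
We choose the constants in the following order. Let $a:=a(\theta+\ve,\ve/400)$ and $a':=a(\theta,\ve)$, and take $\eta>0$ with $e(5\eta)^a\leq1/4$. Take $m\geq m_0(\eta)$ so large that Lemma~\ref{cross} applies with $r=m$, capacity threshold $1$ and error $\eta$. With $c_m$ as in Lemma~\ref{glue}, take $k$ such that
\begin{equation}\label{choicek}
\exp\Bigl(-\frac{a'c_mk}{2(7m)^d}\Bigr)\leq\eta .
\end{equation}
Set $s:=1/(7^dk)$, and take $b>\max(k,2m)$ large enough for Lemma~\ref{finitesize}.

We may assume that $x=0$. Let $U:=B(7b)$, and let $H^+\subset U$ be the union of the boxes $B(by,b)$ over $y\in\Z^d\cap H$. There are at most $7^d$ such boxes. Put $T:=\cI_s\cap H^+$ and $\mu:=e_{S\cap B(b)}/N$, so that $|\mu|\geq kN$. We claim that
\begin{equation}\label{claim}
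\PP_{\theta+\ve}(\Pi(\mu)\nlr T\text{ in }U)\leq5\eta .
\end{equation}
Given the claim, Lemma~\ref{ext} and \eqref{soup} imply that $\E\exp(-s\cp(S'\cap H^+))\leq(5\eta)^a$. Thus $\cp(S'\cap H^+)\geq7^dk$ with probability at least $3/4$, and the proposition follows by subadditivity.

To prove \eqref{claim}, let $\cD$ be the cluster of $T$ in $U$ under $\PP_\theta$. Let $z\in\Z^d\cap B(b)$. Then $B(z,6b)\subset U$, and $H^+$ contains $\Lambda\cap(z+bH)$ and is disjoint from $B(z,2m)$. By Lemma~\ref{finitesize}, $T\lr\Gamma\cap B(z,m)$ in $U$ with probability at least $1-\eta$. Call $z$ \emph{good} if $\cp(\cD\cap B(z,2m))\geq1$. We apply Lemma~\ref{cross} around $z$, this time in the inward direction, with $A=T$ and $O=B(z,m)$. It shows that $z$ is good with probability at least $1-2\eta$.

Let $\mu_z$ be the restriction of $\mu$ to $z+[-\frac12,\frac12)^d$. By Markov's inequality, with probability at least $1-4\eta$ the good points carry at least half of the mass of $\mu$. On this event there is a set $\mathcal Z$ of good points, all congruent modulo $7m$, such that
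\[
\sum_{z\in\mathcal Z}|\mu_z|\geq\frac{kN}{2(7m)^d}.
\]
Condition on $T$ and $\cD$. The edges with both ends outside $\cD$ keep their original law. Add an $\ve$-sprinkling. In the resulting configuration, the cluster of $T$ in $U$ contains each of the sets $\Ext_{\theta,\ve}(\cD;B(z,3m))$, $z\in\mathcal Z$. We apply Lemma~\ref{ext} with intensity $\mu':=e_{\cD\cap B(z,2m)}/N$ and target $\Pi(\mu_z)$, and then Lemma~\ref{glue}. This extension misses $\Pi(\mu_z)$ with probability at most $\exp(-a'c_m|\mu_z|/N)$. The boxes $B(z,3m)$ are disjoint, so these events are conditionally independent. By \eqref{choicek}, they all occur with probability at most $\eta$. This proves \eqref{claim}.
\end{proof}

\begin{theorem}\label{main}
For $d=2$ and $d=3$,
\[
\lim_{R\to\infty}\sigma^{d-1}\bigl(Vp_c(R)-1\bigr)=\theta_c(d).
\]
\end{theorem}

\begin{proof}
By \eqref{scales}, it suffices to prove that $N(Vp_c-1)\to\theta_c$.

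\smallskip
\emph{Lower bound.} Suppose that $p_c\leq p(\theta_0)$ along a sequence, where $0<\theta_0<\theta_c$, and fix $\theta\in(\theta_0,\theta_c)$. Under $\PP_\theta$, let
\[
Z:=N^{-2}\,\#\{x\in\Lambda\cap[0,1)^d:x\lr\infty\}.
\]
By \eqref{meanfield}, $\E Z\geq(\theta-\theta_0)/2$. If $x$ and $y$ both lie in infinite clusters, then each is the start of an open self-avoiding path of length $\lceil N\rceil$. The probability that there are two disjoint such paths is at most $(\lambda/N)^2$, by the BK inequality and Lemma~\ref{apriori}(i). If the paths meet, then $y$ is within $2\lceil N\rceil$ open steps of $x$, and the mean number of such $y$ is at most $CN$. Hence $\E Z^2\leq C$. It follows that
\[
\PP_\theta(\xi_0\lr\infty)=\E(1-e^{-Z})\geq2c_1
\]
for some $c_1>0$ independent of $R$. By \eqref{die}, $\PP_\theta(|\xi_n|\geq c_1N/\lambda)\geq c_1$ for every $n$. Theorem~\ref{conv} now gives $\PP(X_t(1)\geq c_1/\lambda)\geq c_1$ for every $t$. This contradicts the extinction of $X$ for $\theta<\theta_c$.

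\smallskip
\emph{Upper bound.} Suppose that $p_c>p(\theta+2\ve)$ along a sequence, where $\theta>\theta_c$ and $\ve>0$. Pass to a subsequence as in Lemma~\ref{finitesize}, and fix $k$, $b$ and a large $R$ as in Proposition~\ref{step}. Regard $\Z^2$ as a coordinate plane of $\Z^d$. Take a base configuration with law $\PP_{\theta+\ve}$. For each ordered pair $(u,u')$ of nearest neighbors in $\Z^2$, take an independent $(\ve/400)$-sprinkling of the edges of $B(3bu,13b)$. An edge is involved in at most $4\cdot9^2\leq400$ sprinklings, so the union of all these configurations is dominated by $\PP_{\theta+2\ve}$.

We grow a set $S\subset\Lambda$ together with a set of \emph{reached} sites of $\Z^2$. Each reached site $u$ comes with a point $x_u\in\Z^d$ at which $S$ is heavy and such that $\|x_u-3u\|_\infty\leq6$. Initially $S=B(b)$, only the origin is reached, and $x_0=0$. This is legitimate since $\cp(B(b))\geq b^d\geq k$.

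At each stage we pick an untried pair $(u,u')$ with $u$ reached and $u'$ not reached, and we stop if there is none. If $\|x_u-3u'\|_\infty\leq6$, we declare $u'$ reached and set $x_{u'}=x_u$. Otherwise, suppose for definiteness that $u'-u$ is the first basis vector. The first coordinate of $x_u-3u'$ then lies in $[-9,-7]$, and the others lie in $[-6,6]$. Choose the face $H$ whose first side is $[3,6]$ and whose other sides have signs opposite to those of the corresponding coordinates of $x_u-3u'$. Every $y\in x_u+H$ satisfies $\|y-3u'\|_\infty\leq6$. We replace $S$ by its extension in $B(bx_u,7b)\subset B(3bu,13b)$, using the base configuration and the sprinkling attached to $(u,u')$. If the new set is heavy at some $y\in\Z^d\cap(x_u+H)$, we declare $u'$ reached and set $x_{u'}=y$.

An extension is determined by examining only base edges that have an end in the enlarged set. So, at every stage, the base edges with both ends outside $S$ are unexamined, as is the next sprinkling. By Proposition~\ref{step}, each trial succeeds with conditional probability at least $3/4$ given the past. The set of reached sites therefore dominates the cluster of the origin for bond percolation on $\Z^2$ with parameter $3/4$ (compare \cite[Lemma 1]{GM}), and it is infinite with positive probability. In that case $S$ grows without bound. Each of its vertices is joined to the finite set $B(b)$ in the union configuration. Hence there is an infinite cluster with positive probability under $\PP_{\theta+2\ve}$, which is a contradiction.
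\end{proof}

\section{Open problems and questions}\label{sec-open}

\subsection{Dimensions four and five}

For any $d<6$, balancing diffusion against the depletion of vertices leads to the time scale $N=\sigma^{2d/(6-d)}$. When $d\geq4$, the second bound in \eqref{sums} fails and super-Brownian motion has no local time. For $d=4,5$, does $N(Vp_c-1)$ converge once the divergent contributions of short loops are subtracted? Both the limiting process and Lemma~\ref{glue} would have to be renormalized.

\subsection{The critical epidemic and the error term}

Our argument increases $\theta$ by a small amount, so it does not decide whether the continuum epidemic dies out at $\theta=\theta_c$. It also gives no rate in Theorem~\ref{main}, partly because Lemma~\ref{finitesize} rests on compactness. It would be interesting to find the next term in the expansion of $Vp_c$, which presumably depends on the shape of $\Omega$.

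\subsection{The contact process}

In one space dimension, the long range contact process is associated with a stochastic partial differential equation whose phase transition was established by Mueller and Tribe \cite{MT}. There, particles are killed by the current density rather than by the local time. One may ask whether a space-time version of Lemmas~\ref{ext} and~\ref{cross} yields the analog of Theorem~\ref{main} for that model.

\end{document}
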